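\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}
\newcommand{\define}[1]{{\bfseries\itshape #1}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\tr}{^{\mathsf T}}
\newcommand{\dbar}{\bar\partial}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\wid}{wd}

\begin{document}

\title[Complex Zeros and Sum-of-Squares Certificates]{Complex Zeros and Sharp
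Degree Bounds\\ for Sum-of-Squares Certificates in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a positive definite form on $\PP^n$ whose complex zeros lie at
distance at least $\delta$ from the real points. We prove that
$(x_0^2+\dots+x_n^2)^kf$ is a sum of squares once $k\geq Cn/\delta$, where $C$
is an absolute constant. Neither the degree of $f$ nor its minimum enters the
bound. For large $n$ and a doubly exponential range of $\delta$, the order
$n/\delta$ is optimal, even among multipliers adapted to $f$. We also show
that Putinar certificates for polynomials without zeros in a fixed complex
neighbourhood of the constraint set exceed the degree of the polynomial by at
most a constant. The proofs construct polynomial Gram matrices by
$L^2$-extension and by approximating holomorphic syzygies.
\end{abstract}

\maketitle

\section{Overview of Results}

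\noindent
By Artin's solution of Hilbert's Seventeenth Problem, a nonnegative form $f$
has a nonzero sum-of-squares multiplier $g$ for which $fg$ is a sum of squares.
Blekherman, Smith, and Velasco~\cite{BSV} discovered that, on a real projective
curve, the degree of $g$ is controlled by complex geometry and does not depend
on the degree of $f$. They also showed that this independence fails on $\PP^2$.
This paper identifies the cause of the failure. In every dimension, a large
multiplier is needed only when the complex hypersurface defined by $f$ comes
close to the real points.

Write $\Sigma_{2k}$ for the cone of sums of squares of real forms of degree $k$
in $x_0,\dots,x_n$, where $n\geq1$, and set $|x|^2=x_0^2+\dots+x_n^2$. The
\define{width} of a nonconstant positive definite form $f$ is
\[
\wid(f):=\min\bigl\{|y|/|x| : x,y\in\RR^{n+1},\ x\neq0,\ f(x+iy)=0\bigr\}
\in(0,1].
\]
It is the tangent of the Fubini--Study distance between the complex zeros of
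$f$ and $\PP^n(\RR)$.

\begin{theorem}\label{thm:main}
There are absolute constants $C,c,n_0>0$ with the following properties. For
every positive definite form $f$ on $\PP^n$ of degree $2d>0$ and every integer
$k\geq Cn/\wid(f)$, we have $|x|^{2k}f\in\Sigma_{2d+2k}$. Conversely, if
$n\geq n_0$ and $\exp(-e^{n/50})\leq\delta\leq c$, then there is a positive
definite form $f$ on $\PP^n$ with $\wid(f)\geq\delta$ such that $fg$ is not a
sum of squares for any $k\leq cn/\delta$ and any nonzero $g\in\Sigma_{2k}$.
\end{theorem}

\noindent
Forms of a given width have unbounded degree, and the ratio between their
maximum and minimum on the sphere can be exponential in that degree. A single
multiplier nevertheless certifies all of them.

The same principle holds without multipliers on compact semialgebraic sets.
Given real polynomials $b_1,\dots,b_s$ in $N$ variables, set $b_0=1$ and let
$\mathcal Q_t$ consist of the sums $\sum_i\sigma_ib_i$ in which each $\sigma_i$
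is a sum of squares and $\deg(\sigma_ib_i)\leq t$. The quadratic module
$\mathcal Q=\bigcup_t\mathcal Q_t$ is archimedean if it contains $r-|x|^2$ for
some $r\in\RR$.

\begin{theorem}\label{thm:putinar}
Assume that $\mathcal Q$ is archimedean and that
$S=\{x\in\RR^N: b_i(x)\geq0 \text{ for all } i\}$ is nonempty. For every open
neighbourhood $U$ of $S$ in $\CC^N$, there is an integer $k$ such that each
real polynomial $f$ which is positive on $S$ and has no zero in $U$ belongs to
$\mathcal Q_{\deg(f)+k}$.
\end{theorem}

\noindent
No regularity of $S$ or of its description is required.

\subsection*{Relationship with prior results}

Earlier bounds for the multiplier $|x|^{2k}$ are expressed through the degree
$2d$ and the ratio $\kappa=\max f/\min f$ on the sphere. Reznick~\cite{Rez1}
obtained $k=O(nd^2\kappa)$, and Fang and Fawzi~\cite{FF} reduced the dependence
on $\kappa$ to $\kappa^{1/2}$. The optimal dependence of Putinar
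certificates~\cite{Put} on the positivity margin, including the exponent $1/4$
on spheres, was recently announced in~\cite{TB}; see also the approach through
analytic sums of squares in~\cite{ZG}. For forms of fixed degree, those results
can be stronger than ours. However, they give no uniform bound on the forms of
a given width. Some hypothesis beyond positivity is unavoidable in both of our
theorems, even in fixed degree~\cite{Rez2,Sch}.

For arbitrary nonnegative forms and adapted multipliers, the general upper
bound in~\cite{LPR} is a tower of five exponentials. Quadratic bounds on
various surfaces appear in~\cite{BSV,BSSV}, and~\cite{CP} determines when a
quadratic multiplier suffices. The lower bounds in~\cite{BSV} and~\cite{BGP}
are linear in $d$ and in $n$ respectively. We do not obtain a bound polynomial
in $n$ and $d$ for all nonnegative forms: our upper bounds say nothing about
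forms with real zeros.

\subsection*{Main ideas}

The function $f$ has a holomorphic square root near the real sphere. We work in
the Hilbert space of polynomials attached to the weight $1/|f|$, in which this
root has unit size. If $h$ is the vector formed by an orthonormal basis, then
the entries of $h$ have degree $d+O(n/\delta)$. Extending $f$ from the diagonal
of $\CC^{n+1}\times\CC^{n+1}$ gives an identity $f=h\tr Bh$ in which $B$ is a
polynomial matrix of bounded norm and degree $O(n/\delta)$. The square root
shows how to make $B$ positive definite using holomorphic syzygies of $h$. The
central step, Lemma~\ref{lem:runge}, approximates these by polynomial syzygies.
The degree of $f$ then affects only the size of the matrices, and all of our
estimates are independent of that size.

Several ingredients have a history. Bergman spaces produce Hermitian sums of
squares in~\cite{Qui,CD}, the Ohsawa--Takegoshi Theorem is applied to a
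diagonal in~\cite{DEL}, and polynomial approximation through the
$\dbar$-equation is classical~\cite{Lev}. Lemma~\ref{lem:sphere} is a variant
of the kernel method of~\cite{Rez1,FF}. Zero-free regions govern complexity in
a different setting in~\cite{Bar}. The converse in Theorem~\ref{thm:main} uses
random forms, in the spirit of~\cite{Ble}.

\subsection*{Explicit examples}

Example~\ref{exa:products} gives one multiplier for products of arbitrarily
many factors. Example~\ref{exa:thin} shows that the order $1/\delta$ remains
necessary below the range covered by Theorem~\ref{thm:main}. The same
construction, in Example~\ref{exa:nd}, yields a lower bound of order $nd$ for
Hilbert's Seventeenth Problem.

\section{Plurisubharmonic Weights at a Fixed Scale}\label{sec:weights}

\noindent
This section develops weights of logarithmic growth $O(1/\delta)$ that separate
points at distance $\delta$, and derives an extension lemma from them.

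Here and in Section~\ref{sec:gram}, fix $N\geq1$ and an odd integer
$E\geq100$, and set
\[
\delta:=1/E,\qquad m:=102NE .
\]
Let $\lambda$ be Lebesgue measure on $\CC^N$, scaled so that a ball of radius
$\delta$ has mass $1$. We write $a\lesssim b$ when $a\leq C^Nb$ for an absolute
constant $C$; for instance, $e^{m\delta}\lesssim1$. Vectors carry the Euclidean
norm, matrices carry the operator norm, and $z\cdot w=\sum_jz_jw_j$ is bilinear.
We abbreviate plurisubharmonic to psh. We repeatedly use that an entire
function $p$ with $\int|p|^2(1+|z|)^{-2t}d\lambda<\infty$ is a polynomial of
degree at most $t$.

The Green function $G_1(\zeta)=|\Im\arccos\zeta|$ of $[-1,1]$ is continuous and
subharmonic, and $\{G_1\leq t\}$ is the solid ellipse with semi-axes $\cosh t$
and $\sinh t$. The Chebyshev polynomial $T_E$ satisfies
$\sinh(EG_1)\leq|T_E|\leq e^{EG_1}$. Bounding the derivative of $\arccos$ shows
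that $G_1(\zeta)\leq2|\Im\zeta|$ for $|\zeta|\leq\sqrt3/2$. Let
$\mathbb B=\{a\in\RR^N:|a|\leq\frac12\}$ and define the continuous psh function
\[
G(z):=\max_{a\in\mathbb B}G_1(a\cdot z).
\]
Its zero set is the real ball of radius $2$. The properties of $G_1$, including
the convexity and symmetry of the ellipses, give
\begin{gather}
|\Im z|\leq2\sinh G(z),\qquad
G(z)\leq|\Im z|\ \text{ if } |z|\leq\sqrt3, \label{eq:G1}\\
|z|/3\leq e^{G(z)}\leq1+|z|,\qquad
G\bigl(\tfrac{z-w}{2}\bigr)\leq\max\{G(z),G(w)\}. \label{eq:G2}
\end{gather}

\begin{lemma}\label{lem:weights}
There are psh functions $\Lambda,\gamma$ on $\CC^N$ and $\Gamma$ on
$\CC^N\times\CC^N$ such that:
\begin{enumerate}
\item[(a)] $0\leq\Lambda\leq100(1+EG)$, and $\Lambda(z)=E^2|\Im z|^2$ when
$G(z)<3\delta$;
\item[(b)] $\frac1{12}\min\{1,E|v|\}\leq e^{\gamma(v)}\leq e^{EG(v/2)}$, and
$e^{\gamma(v)}=O(|v|)$ near $0$;
\item[(c)] $e^{\Gamma(z,w)-EG(w)}$ is at most $2e^{EG(z)}$, is locally
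$O(|z-w|)$, and is at least $\frac1{12}e^{-5}\min\{1,E|z-w|\}$ when
$G(z)\leq3\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Set $\Lambda=\max\{E^2|\Im z|^2,100(EG-3)\}$ where $G<4\delta$, and
$\Lambda=100(EG-3)$ elsewhere. By \eqref{eq:G1}, we have $E^2|\Im z|^2\leq81$
where $G\leq4\delta$. Hence the two definitions agree near $\{G=4\delta\}$,
and the claims follow.

(b) Set $\gamma(v)=\log\max_{a\in\mathbb B}|T_E(a\cdot v/2)|$. The upper bounds
hold because $|T_E|\leq e^{EG_1}$ and $T_E$ is odd. From
$T_E(\zeta)=\pm\sin(E\arcsin\zeta)$, we get $|T_E(\zeta)|\geq E|\zeta|/2$ for
$|\zeta|\leq\delta/4$. For the lower bound, choose $a\in\mathbb B$ with
$|a\cdot v/2|=\min\{|v|,\delta\}/6$.

(c) Let $\Gamma(z,w)$ be the larger of $\gamma(z-w)$ and
$\log\max_{a\in\mathbb B}|T_E(a\cdot z)-T_E(a\cdot w)|$. The upper bounds follow
as in (b), using \eqref{eq:G2}. If $EG(w)\leq5$, then (b) gives the lower
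bound. If $EG(w)>5$ and $EG(z)\leq3$, then
$e^\Gamma\geq\sinh(EG(w))-e^3\geq e^{EG(w)}/4$.
\end{proof}

We use two standard $L^2$-theorems. Let $(y,v)$ be coordinates on
$\CC^{N'}\times\CC^N$, where $N'\geq0$, let $dy$ be any multiple of Lebesgue
measure, and let $\Phi$ be psh on this product.
\begin{enumerate}
\item[(H)] Let $\alpha=\sum_j\alpha_j\,d\bar v_j$ be smooth and $\dbar$-closed
with $\int|\alpha|^2e^{-\Phi}<\infty$. If $\Phi-\beta|v|^2$ is psh near the
support of $\alpha$ for a constant $\beta>0$, then $\dbar u=\alpha$ has a
solution with $\int|u|^2e^{-\Phi}\leq2\beta^{-1}\int|\alpha|^2e^{-\Phi}$.
\item[(OT)] Every entire function $p(y)$ with
$I:=\int|p|^2e^{-\Phi(y,0)}dy<\infty$ extends from $\{v=0\}$ to a holomorphic
function $F$ on $\{|v|<\delta\}$ with
$\iint_{|v|<\delta}|F|^2e^{-\Phi}\,dy\,d\lambda(v)\leq I$.
\end{enumerate}
The first is H\"ormander's estimate~\cite{Hor}, in the form for semipositive
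singular weights~\cite[\S\S4--5]{Dem}. The solution of least norm depends
linearly on $\alpha$. The second is the Ohsawa--Takegoshi Theorem~\cite{OT} with
the constant in \cite[Theorem~3.1]{BL}, applied to the negative psh function
$\log|v/\delta|^2$.

\begin{lemma}\label{lem:extend}
In the setting of \textup{(OT)}, the function $p$ has an entire extension $F$
with
\[
\iint|F|^2e^{-\Phi-mG(v/2)}\,dy\,d\lambda(v)\lesssim I .
\]
\end{lemma}

\begin{proof}
Let $F_0$ be the extension provided by (OT). Choose a smooth function
$0\leq\chi(v)\leq1$ which equals $1$ for $|v|\leq\delta/2$, has compact support
in $|v|<\delta$, and satisfies $|\nabla\chi|\leq4E$. Apply (H) to
$F_0\,\dbar\chi$ with the weight $\Phi'=\Phi+2N\gamma(v)+\Lambda(v/2)$ and
$\beta=E^2/8$. Since $e^{-2N\gamma}\leq24^{2N}$ on the support of $\dbar\chi$,
we obtain a solution with $\iint|u|^2e^{-\Phi'}\lesssim I$. Near $\{v=0\}$, the
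function $u$ is holomorphic and $|v|^{-2N}$ is not integrable, so $u(y,0)=0$.
As $\Phi'\leq\Phi+100+mG(v/2)$, the function $F=\chi F_0-u$ works.
\end{proof}

Taking $N'=0$, $\Phi=0$, and $p=1$ produces a polynomial $P$ of degree at most
$m/2$ with $P(0)=1$. Replacing its coefficients by their real parts does not
increase the integral, so we take $P$ to be real. By \eqref{eq:G2},
\begin{equation}\label{eq:peak}
\int|P(z-x)|^2e^{-mG(z)}d\lambda(z)\lesssim1
\qquad\text{whenever } G(x)\leq3\delta .
\end{equation}
This peak polynomial converts integral estimates into pointwise ones without
losing a power of $\delta$.

\section{Polynomial Gram Matrices}\label{sec:gram}

\noindent
We now represent a polynomial with a holomorphic square root by a positive
definite polynomial matrix whose degree does not involve that of the
polynomial.

Fix a nonempty compact set $K\subset\{x\in\RR^N:|x|\leq3/2\}$, and write $K_t$
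for its open $t$-neighbourhood in $\CC^N$. By \eqref{eq:G1}, we have $G<t$ on
$K_t$ for $t\leq4\delta$. Throughout this section, $f$ is a real polynomial of
degree at most $2d$ such that
\begin{equation}\label{eq:root}
f>0\text{ on }K,\qquad f=\varphi^2\text{ on }K_{4\delta}
\text{ for a holomorphic function $\varphi$ without zeros.}
\end{equation}
Set $\psi=\log|f|+2mG$, and let $\HH$ be the Hilbert space of entire functions
$q$ with $\|q\|^2=\int|q|^2e^{-\psi}d\lambda<\infty$. It consists of
polynomials of degree at most $d+m$. The weight is invariant under conjugation,
so $\HH$ has an orthonormal basis of real polynomials. Let
$h=(h_1,\dots,h_r)\tr$ be such a basis and set $\xi=h/\varphi$.

\begin{lemma}\label{lem:gram}
There is a real symmetric polynomial matrix $B$ of degree at most $m/2$ with
$h\tr Bh=f$. On $K_{3\delta}$, we have $\|B\|\lesssim1$ and $|\xi|\lesssim1$.
\end{lemma}

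\begin{proof}
For $z\in K_{3\delta}$ and $q\in\HH$, the mean value inequality on the ball of
radius $\delta$ about $z$ gives
$|q(z)/\varphi(z)|^2\leq e^{8m\delta}\|q\|^2$. Thus $|\xi(z)|\lesssim1$.

Let $\mathcal P$ be the space of entire functions $p$ with
$I(p):=\int|p|^2e^{-mG}d\lambda<\infty$. By \eqref{eq:G2}, it consists of all
polynomials below a certain degree, so it is invariant under translation. For
$p\in\mathcal P$, apply Lemma~\ref{lem:extend} to $fp$, in the coordinates
$(y,v)=(z,z-w)$ and with
\[
\Phi=\log|f(z)|+\log|f(w)|+mG(z).
\]
On the diagonal the factors of $f$ cancel, leaving the integral $I(p)$. By
\eqref{eq:G2}, the extension $F$ satisfies
$\iint|F|^2e^{-\psi(z)-\psi(w)}d\lambda\,d\lambda\lesssim I(p)$, so it lies in
$\HH\otimes\HH$. Hence there is a constant matrix $B_p$ with $h\tr B_ph=fp$
whose squared Hilbert--Schmidt norm is $\lesssim I(p)$. Choose the solution
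$B_p$ of least Hilbert--Schmidt norm. It is symmetric, linear in $p$, and real
when $p$ is real.

Define $B(x):=B_{P(\,\cdot\,-x)}$. This is a polynomial in $x$ of degree at
most $m/2$, and $h(z)\tr B(x)h(z)=f(z)P(z-x)$. Setting $z=x$ gives the identity,
and \eqref{eq:peak} gives the bound.
\end{proof}

The rate of polynomial approximation is measured by one further weight.

\begin{definition}
Let $K'\subseteq K$ be compact and nonempty. A \define{barrier} of degree $M$
for $K'$ is a continuous psh function $W\geq0$ on $\CC^N$ with
$W(z)\leq M\log(1+|z|)+O(1)$, together with a radius $0<\rho\leq\delta$. Its
\define{error} is
\[
\varepsilon:=(\delta/\rho)^Ne^{W_0-W_1},\qquad\text{where }
W_0=\sup_{K'_\rho}W\text{ and }W_1=\inf_{\CC^N\setminus K_{2\delta}}W .
\]
\end{definition}

Call a map $s$ with values in $\CC^r$ a \define{syzygy} if $s\cdot h=0$.

\begin{lemma}\label{lem:runge}
Fix a barrier of degree $M$ and error $\varepsilon$ for $K'$. There is a linear
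map $s\mapsto\tilde s$ from bounded holomorphic syzygies on $K_{3\delta}$ to
polynomial syzygies of degree at most $M+m$ such that
\[
\sup_{K'}|\tilde s-s|\lesssim\varepsilon\sup_{K_{3\delta}}|s| .
\]
The same holds with `syzygies' replaced by `maps to $\CC^r$' in both places.
\end{lemma}

\begin{proof}
We first prove an integral estimate for a syzygy $s$. The function
$F(z,w)=s(z)\cdot h(w)$ is holomorphic on $K_{3\delta}\times\CC^N$, vanishes on
the diagonal, and satisfies $\int|F(z,w)|^2e^{-\psi(w)}d\lambda(w)=|s(z)|^2$.
We claim that
\begin{equation}\label{eq:hardy}
\int|F(z,w)|^2e^{-\psi(w)}\max\{1,\delta/|z-w|\}^{2N}d\lambda(w)
\lesssim|s(z)|^2\qquad\text{for }z\in K_{3\delta}.
\end{equation}
Only the ball $|w-z|<\delta$ needs attention. There we have
$e^{-8m\delta}|\varphi|^{-2}\leq e^{-\psi}\leq|\varphi|^{-2}$, and
$F(z,\cdot)/\varphi$ is holomorphic and vanishes at the centre. Its homogeneous
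Taylor components are orthogonal for every radial weight. Inserting
$(\delta/|z-w|)^{2N}$ multiplies the squared norm of the component of degree
$j\geq1$ by $(N+j)/j\leq N+1$. This proves \eqref{eq:hardy}.

Choose a smooth function $0\leq\chi(z)\leq1$ which equals $1$ on $K_{2\delta}$,
has compact support in $K_{3\delta}$, and satisfies $|\nabla\chi|\leq2E$. The
weight
\[
\Phi(z,w)=2W(z)+\Lambda(z)+\psi(w)+2N\bigl(\Gamma(z,w)-EG(w)\bigr)
\]
is psh because $\psi-2NEG=\log|f|+2(m-NE)G$ is psh. Let $u$ be the solution of
$\dbar u=F\,\dbar\chi$ of least norm for this weight. Combining (H), in which
$v=z$ and $\beta=E^2/2$, with Lemma~\ref{lem:weights}(c) and \eqref{eq:hardy}
gives
\[
\iint|u|^2e^{-\Phi}\,d\lambda\,d\lambda\lesssim
e^{-2W_1}\int_{K_{3\delta}}|s|^2d\lambda .
\]
Over $K_{2\delta}$, the function $u$ is holomorphic, and the pole of $\Gamma$
forces it to vanish on the diagonal. Hence the entire function $\chi F-u$
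vanishes on the whole diagonal. Lemma~\ref{lem:weights} also gives
\begin{equation}\label{eq:upper}
\Phi(z,w)\leq2W(z)+mG(z)+\psi(w)+100+2N\log2 .
\end{equation}
Therefore $(\chi F-u)(z,\cdot)$ lies in $\HH$ for almost every $z$, and so for
every $z$ because $\HH$ is finite-dimensional. We may thus write
$\chi F-u=(\mathcal Rs)(z)\cdot h(w)$ with $\mathcal Rs$ entire and linear in
$s$. By \eqref{eq:upper}, the map $\mathcal Rs$ is a polynomial of degree at
most $M+m/2$, and it is a syzygy. Over $K_{2\delta}$ we have
$u=(s-\mathcal Rs)(z)\cdot h(w)$, so \eqref{eq:upper} yields
\[
\int_{K'_\rho}|s-\mathcal Rs|^2d\lambda\lesssim
e^{2W_0-2W_1}\int_{K_{3\delta}}|s|^2d\lambda .
\]
A ball of radius $\rho$ has mass $(\rho/\delta)^{2N}$, so the mean value
inequality gives
\begin{equation}\label{eq:L2}
|s(x)-(\mathcal Rs)(x)|^2\lesssim\varepsilon^2\int_{K_{3\delta}}|s|^2d\lambda
\qquad\text{for }x\in K'.
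\end{equation}

We now localize. For $x\in\CC^N$, set $s_x(z)=P(z-x)s(z)$ and define
$\tilde s(x)=(\mathcal Rs_x)(x)$. Since $\mathcal R$ is linear, $\tilde s$ is a
polynomial syzygy of degree at most $M+m$. For $x\in K'$, we have $s_x(x)=s(x)$,
and \eqref{eq:peak} shows that
$\int_{K_{3\delta}}|s_x|^2d\lambda\lesssim\sup|s|^2$. Applying \eqref{eq:L2} to
$s_x$ proves the first assertion.

For an arbitrary map $s$, solve $\dbar u=s\,\dbar\chi$ componentwise on $\CC^N$
with least norm for the weight $2W+\Lambda$, and set $\mathcal Rs=\chi s-u$.
Summing the estimates (H) over the components gives the same degree bound and
the inequality \eqref{eq:L2}. The localization is unchanged.
\end{proof}

\begin{theorem}\label{thm:gram}
There is an absolute constant $C_0>1$ with the following property. Assume
\eqref{eq:root}, fix a barrier of degree $M$ and error $\varepsilon\leq1$ for
$K'$, and set $\eta=C_0^{-N}$. There exist a real polynomial vector $q$ and a
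real symmetric polynomial matrix $R$, both of degree at most $2M+3m$, such that
\[
f=(q\cdot h)^2+h\tr(\eta I+R)h\qquad\text{and}\qquad
\sup_{K'}\|R\|\lesssim\varepsilon .
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:gram}, we can choose $C_0$ so that $\eta|\xi|^2\leq1/2$ on
$K_{3\delta}$. On that set we have $\xi\tr B\xi=1$, and
\[
\Pi_0=\xi\xi\tr B,\qquad q_0=\sqrt{1-\eta\,\xi\cdot\xi}\;B\xi
\]
are holomorphic, have norm $\lesssim1$, and are real on $K$. They satisfy
\[
\Pi_0h=h,\qquad\Pi_0\tr(B-\eta I)\Pi_0=q_0q_0\tr .
\]
For each $a\in\CC^r$, the map $(I-\Pi_0)\tr a$ is a syzygy of norm
$\lesssim|a|$. Its approximation from Lemma~\ref{lem:runge} is linear in $a$,
so it equals $(I-\Pi)\tr a$ for a polynomial matrix $\Pi$ of degree at most
$M+m$. Thus $\Pi h=h$ identically, and $\|\Pi-\Pi_0\|\lesssim\varepsilon$ on
$K'$. The same lemma gives a polynomial vector $q$ of degree at most $M+m$ with
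$|q-q_0|\lesssim\varepsilon$ on $K'$. Taking real parts of the coefficients of
$\Pi$ and $q$ preserves all of these properties. Set
$R=\Pi\tr(B-\eta I)\Pi-qq\tr$. Then $\|R\|\lesssim\varepsilon$ on $K'$, and
$\Pi h=h$ gives $h\tr Rh=f-\eta\,h\cdot h-(q\cdot h)^2$.
\end{proof}

\section{Upper Bounds for Certificates}\label{sec:upper}

\noindent
It remains to certify the positivity of $\eta I+R$ at a cost independent of the
size of this matrix. We treat the sphere first, keeping track of constants, and
then general semialgebraic sets. Until Lemma~\ref{lem:module}, we have $N=n+1$.
Integrals over the unit sphere $\SS^n$ use the invariant probability measure.

\begin{lemma}\label{lem:sphere}
Let $R$ be a real symmetric polynomial matrix of degree at most $t$ with
$\|R\|\leq1$ on $\SS^n$. Then $2^{N/2}I+R$ agrees on $\SS^n$ with a sum of
matrices $pp\tr$, where each $p$ is a real polynomial vector of degree at most
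$2t$.
\end{lemma}

\begin{proof}
Let $Y_t(x,y)$ be the reproducing kernel for the polynomial functions of degree
at most $t$ on $\SS^n$, and let $r_t$ be the dimension of that space. By
invariance, $Y_t(x,x)=\int Y_t(x,y)^2dy=r_t$. Since
$\binom{n+t}{n}\leq r_t\leq2\binom{n+t}{n}$, the number
$\theta=(r_{2t}/r_t)^{1/2}$ is at most $2^{N/2}$. Set
$\alpha=Y_{2t}/\sqrt{r_{2t}}$ and $\beta=Y_t/\sqrt{r_t}$. Reproducing
$y\mapsto Y_t(x,y)R(y)$ at $x$ gives $R(x)=\theta\int\alpha\beta R(y)\,dy$.
Therefore
\[
\theta I+R(x)=\frac\theta4\int\Bigl((\alpha+\beta)^2\bigl(I+R(y)\bigr)
+(\alpha-\beta)^2\bigl(I-R(y)\bigr)\Bigr)dy .
\]
For each $y$, the integrand has a positive semidefinite Gram matrix in the
monomials in $x$ of degree at most $2t$, and this matrix is continuous in $y$.
Integrating and factoring it proves the lemma.
\end{proof}

\begin{theorem}\label{thm:upper}
There is an absolute constant $C$ such that $|x|^{2k}f\in\Sigma_{2d+2k}$ for
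every positive definite form $f$ on $\PP^n$ of degree $2d>0$ and every integer
$k\geq Cn/\wid(f)$.
\end{theorem}

\begin{proof}
Let $E$ be the least odd integer with $E\geq100/\wid(f)$. Set
$K=\{x\in\RR^N:\frac12\leq|x|^2\leq\frac32\}$ and $K'=\SS^n$. A point
$x+iy\in K_{4\delta}$ satisfies $|y|/|x|<8\delta<\wid(f)$, so $f$ has no zeros
on $K_{4\delta}$. Scaling $y$ to zero deforms $K_{4\delta}$ onto its real
points, where $f>0$. Hence $f$ has a holomorphic logarithm on $K_{4\delta}$, and
\eqref{eq:root} holds.

Consider $V(z)=\max\{G(z),G_1(2z\cdot z-2)\}$. If $V(x+iy)<\delta/4$, then
$|y|\leq0.6\,\delta$ by \eqref{eq:G1}, and
$2\bigl||x|^2-|y|^2-1\bigr|\leq\cosh(\delta/4)$. This gives
$\bigl||x|^2-1\bigr|\leq\frac12+\delta^2$, so $x+iy\in K_{2\delta}$. On the
other hand, take $\rho=\delta/80$. On $K'_\rho$ we have $G\leq\rho$ and
$|2z\cdot z-2|\leq5\rho$, so $V\leq10\rho=\delta/8$. Thus, for each positive
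integer $L$, the function $LV$ is a barrier of degree $2L$ with error at most
$80^Ne^{-L\delta/8}$.

Take $L=C_1NE$ with $C_1$ a large absolute integer. The matrix in
Theorem~\ref{thm:gram} then satisfies $\|R\|\leq2^{-N/2}\eta$ on $\SS^n$. Apply
Lemma~\ref{lem:sphere} to $2^{N/2}R/\eta$. It follows that $f$ agrees on
$\SS^n$ with a sum of squares of polynomials of degree at most $d+k_0$, where
$k_0=m+2(4L+3m)=O(n/\wid(f))$.

Let $k\geq k_0$. Since $f$ is even, averaging over $x\mapsto-x$ lets us assume
that each of these polynomials is even or odd. If the parity of such a
polynomial $p$ differs from that of $d+k$, replace $p^2$ by $\sum_j(x_jp)^2$.
Every polynomial now agrees on $\SS^n$ with a form of degree $d+k$, and
homogenizing gives $|x|^{2k}f\in\Sigma_{2d+2k}$.
\end{proof}

The width can be estimated one great circle at a time.

\begin{lemma}\label{lem:circle}
Let $f$ be positive definite of degree $2d>0$. If, for all orthonormal
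$a,b\in\RR^N$, the function $F(\theta)=f(a\cos\theta+b\sin\theta)$ has no zero
with $|\Im\theta|<t$, then $\wid(f)\geq\tanh t$. In particular,
$\wid(f)\geq1/(3d\sqrt\kappa)$, where $\kappa=\max f/\min f$ on $\SS^n$.
\end{lemma}

\begin{proof}
Let $z=x+iy$ be a zero of $f$ with $|y|<|x|$. Then $z\cdot z\neq0$, so $z$ is
proportional to some $a\cos\theta+b\sin\theta$. With $\tau=\tanh|\Im\theta|$,
we have
\[
\frac{1-\tau^2}{1+\tau^2}=\frac{|z\cdot z|}{|z|^2}\geq
\frac{|x|^2-|y|^2}{|x|^2+|y|^2},
\]
so $|y|/|x|\geq\tau\geq\tanh t$. For real $\theta$ and $t$, Taylor's formula and
Bernstein's inequality give
$\Re F(\theta+it)\geq\min f-(\cosh(2dt)-1)\max f$. This is positive when
$2d|t|\leq\kappa^{-1/2}$, which proves the last claim.
\end{proof}

\begin{example}[Long products]\label{exa:products}
Let $f_1,\dots,f_j$ be positive definite forms of degree at most $2d$, each
with $\max/\min$ at most $\kappa$ on the sphere. The width of a product is the
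least width of a factor. Hence $|x|^{2k}f_1\cdots f_j$ is a sum of squares for
all $k\geq3Cnd\sqrt\kappa$, however large $j$ is. Multiplying certificates for
the factors gives an exponent linear in $j$, and bounds in terms of the ratio
$\max/\min$ of the product can be exponential in $j$. \hfill$\diamond$
\end{example}

For the rest of this section, $\mathcal Q$ and $S$ are as in
Theorem~\ref{thm:putinar}. Putinar's Theorem~\cite{Put} states that
$\mathcal Q$ contains every polynomial that is positive on $S$.

\begin{lemma}\label{lem:module}
Let $K\supseteq S$ be a compact subset of $\RR^N$ with nonempty interior, and
fix $t$. There are finitely many polynomials $\pi_i\in\mathcal Q$ with the
following property. For every real symmetric polynomial matrix $R$ of any size,
with $\deg R\leq t$ and $\|R\|\leq1/2$ on $K$, we have $I+R=\sum_i\pi_iA_i$ for
constant positive semidefinite matrices $A_i$.
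\end{lemma}

\begin{proof}
Choose points $y_1,\dots,y_J\in K$ and polynomials $l_1,\dots,l_J$ such that
$p=\sum_ip(y_i)l_i$ whenever $\deg p\leq t$. Set $\theta=1/(4J)$. Take a fine
continuous partition of unity on $K$, choose a point $x_j$ in the support of
each member, and approximate the square root of that member by a polynomial
$p_j$. In this way we arrange that, on $K$, we have $\sum_jp_j^2<3/2$ and each
$e_i=l_i-\sum_jl_i(x_j)p_j^2$ satisfies $|e_i|<\theta$. Since
$R=\sum_jp_j^2R(x_j)+\sum_ie_iR(y_i)$, we get
\begin{multline*}
I+R=\Bigl(\tfrac34-\tfrac12\sum_jp_j^2\Bigr)I
+\sum_jp_j^2\bigl(\tfrac12I+R(x_j)\bigr)\\
+\tfrac12\sum_i\Bigl((\theta+e_i)\bigl(I+R(y_i)\bigr)
+(\theta-e_i)\bigl(I-R(y_i)\bigr)\Bigr).
\end{multline*}
Each scalar coefficient is independent of $R$, and is either a square or
positive on $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:putinar}]
Rescale so that $S$ lies in the unit ball. A compact semialgebraic set is a
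neighbourhood retract, so there is a retraction $\varrho$ onto $S$ from a
neighbourhood in $\CC^N$. Choose $\delta=1/E$ so small that, for all
$z\in S_{5\delta}$, the point $\varrho(z)$ is defined and the segment from $z$
to $\varrho(z)$ lies in $U$. Let $K=K'$ be the set of real points at distance
at most $\delta$ from $S$. For any $f$ as in the theorem, the map
$f\colon S_{5\delta}\to\CC\setminus\{0\}$ is homotopic to the positive function
$f\circ\varrho$, so it has a holomorphic logarithm. Each point of $K$ is joined
to $S$ by a real segment in $U$, so $f>0$ on $K$. Thus \eqref{eq:root} holds
with $d=\lceil\deg(f)/2\rceil$.

By the Weierstrass Theorem, there is a polynomial $p$ with $|p|\leq1$ on $K$
and $|p|>1$ at all real $x\notin K_{2\delta}$ with $|x|\leq2$. The function
$V=\max\{G,\log|p|\}$ vanishes on $K$, is positive outside $K_{2\delta}$, and
tends to infinity with $|z|$. For a small fixed $\rho$, the error of the barrier
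$LV$ therefore tends to $0$ as $L\to\infty$. Fix $L$, independently of $f$, so
that Theorem~\ref{thm:gram} gives $\|R\|\leq\eta/2$ on $K$. Applying
Lemma~\ref{lem:module} to $R/\eta$ yields
$f=(q\cdot h)^2+\eta\sum_i\pi_i\,h\tr A_ih$. Here $\deg h\leq d+m$, while $m$,
the $\pi_i$, and the bound on $\deg q$ do not depend on $f$.
\end{proof}

\section{Lower Bounds for Arbitrary Multipliers}\label{sec:lower}

\noindent
This section shows that adapting the multiplier to $f$ cannot improve the order
of our bound. The extremal forms are small random perturbations of $|x|^{2d}$.
A second construction covers arbitrarily small widths. The letter $C$ denotes
absolute constants which may vary between occurrences.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c_1>0$ such that the following holds for all
large $n$. If $k\geq n$ and $\lceil n\log k\rceil\leq(3/2)^{n/16}$, then there
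is a positive definite form $f$ of degree $8k$ on $\PP^n$ with
$\wid(f)\geq c_1n/k$ such that $fg\notin\Sigma_{10k}$ for all nonzero
$g\in\Sigma_{2k}$.
\end{theorem}

\begin{proof}
Let $V_j\subset L^2(\SS^n)$ be the space of real forms of degree $j$. Write
$D_j=\binom{n+j}{n}$ for its dimension and $Z_j$ for its reproducing kernel, so
that $Z_j(x,x)=\int Z_j(x,y)^2dy=D_j$. Set $\vartheta=(2/3)^{n/4}$ and
$s=\lceil n\log k\rceil$. We have $s\leq\vartheta^{-1/4}$ by hypothesis, and
\[
D_{2k}/D_{8k}\leq D_{5k}/D_{8k}\leq
\Bigl(\frac{5k+n}{8k+n}\Bigr)^n\leq\vartheta^4 .
\]
Let $\Psi$ be the centred Gaussian element of $V_{8k}$ with covariance
$Z=Z_{8k}/D_{8k}$. Thus $\EE\Psi(x)^2=1$ and $\int Z(x,y)^2dy=1/D_{8k}$. We
estimate three random quantities.

First, a form $p\in V_j$ with $j\leq8k$ satisfies
$\|p\|_\infty^{2s}=\|p^s\|_\infty^2\leq D_{8ks}\int p^{2s}$, and
$D_{8ks}\leq(8ks+1)^n\leq C^s$. Gaussian moments therefore give
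$\EE\|\Psi\|_\infty\leq C\sqrt s$.

Second, let $\Theta$ be the orthogonal projection of $\Psi^2-1$ onto $V_{2k}$.
Each $\Theta(x)$ is a centred quadratic polynomial in Gaussian variables. By
Schur's test, its variance satisfies
\[
2\iint Z_{2k}(x,y)Z_{2k}(x,y')Z(y,y')^2\,dy\,dy'\leq2D_{2k}/D_{8k}
\leq2\vartheta^4 .
\]
The $L^{2s}$-norm of such a random variable is at most $2s$ times its
$L^2$-norm \cite[Chapter~5]{Jan}. Hence
$\EE\|\Theta\|_\infty\leq Cs\vartheta^2$.

Third, let $T$ be the symmetric operator on $V_{5k}$ with quadratic form
$p\mapsto\int\Psi p^2$. For a unit vector $p$, Schur's test and the
Cauchy--Schwarz inequality give
\[
\EE\|Tp\|^2=\iint Z(x,y)Z_{5k}(x,y)p(x)p(y)\,dx\,dy
\leq(D_{5k}/D_{8k})^{1/2}\leq\vartheta^2 .
\]
A centred Gaussian symmetric matrix of size $D$ satisfies
$\EE\|T\|\leq(2\|\EE T^2\|\log(2D))^{1/2}$; see \cite[Theorem~4.1.1]{Tro}. Hence
$\EE\|T\|\leq C\vartheta\sqrt s$.

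By Markov's inequality, we may fix $\Psi$ so that each of the three quantities
is at most four times its expectation. For large $n$, this gives
\[
\vartheta^{1/2}\|\Psi\|_\infty\leq\vartheta^{1/4},\qquad
\|\Theta\|_\infty\leq\tfrac12,\qquad\|T\|<\tfrac16\vartheta^{1/2}.
\]
Set $f=|x|^{8k}+\vartheta^{1/2}\Psi$. On a great circle, $f-1$ is a
trigonometric polynomial of degree at most $8k$ bounded by $\vartheta^{1/4}$,
so its modulus at a complex angle $\theta$ is at most
$\vartheta^{1/4}e^{8k|\Im\theta|}$. Lemma~\ref{lem:circle} gives
$\wid(f)\geq\tanh\bigl(n\log(3/2)/(128k)\bigr)\geq c_1n/k$.

Suppose that $g\in\Sigma_{2k}$, $\int g=1$, and $fg\in\Sigma_{10k}$. On the
sphere, both $g$ and $fg$ are sums of squares from $V_{5k}$, and $\int fg\leq2$.
It follows that
\[
\tfrac12\vartheta^{1/2}\leq\vartheta^{1/2}\Bigl(1+\int g\Theta\Bigr)
=\vartheta^{1/2}\int g\Psi^2=\int fg\Psi-\int g\Psi\leq3\|T\|,
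\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first assertion is Theorem~\ref{thm:upper}. For the second, take $c=c_1/2$
and apply Theorem~\ref{thm:lower} with $k=\lfloor c_1n/\delta\rfloor$. Its
hypotheses hold for large $n$ because $e^{1/50}<(3/2)^{1/16}$. Multipliers of
smaller degree are also excluded, as they can be multiplied by a power of
$|x|^2$.
\end{proof}

Our last two examples start from a theorem of Grigoriev~\cite{Gri} and
Schoenebeck~\cite{Scho} on parity constraints. There is a constant $c_0>0$ such
that, for all large $\ell$, there exist signed squarefree cubic monomials
$\mu_i$ in $\ell$ variables and a linear functional $\LL$ on the real functions
on $\{\pm1\}^\ell$ with the following properties. The average $p$ of the $\mu_i$
satisfies $|p|\leq1/2$ on $\{\pm1\}^\ell$, and hence on $[-1,1]^\ell$. Moreover,
$\LL(1)=1$, and $\LL(\mu_iq^2)=\LL(q^2)\geq0$ for all $i$ whenever
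$\deg q\leq c_0\ell$. We measure the degree of a trigonometric polynomial by
the $1$-norms of its frequencies.

\begin{lemma}\label{lem:torus}
Fix an integer $\nu\geq1$, a real number $A$, and
$a_1,\dots,a_\ell\in[0.95,1]$. Set
\[
F(\theta)=\tfrac34-p(a_1\cos\nu\theta_1,\dots,a_\ell\cos\nu\theta_\ell)
+A\sum_j\sin^4\nu\theta_j .
\]
If $\sigma$ and $F\sigma$ are both sums of squares of real trigonometric
polynomials of degree at most $c_0\ell\nu/2$, then $\sigma=0$.
\end{lemma}

\begin{proof}
For a trigonometric polynomial $H$, a point $\theta$ of the torus, and
$x\in\{\pm1\}^\ell$, let $H_\theta(x)$ be the average of $H$ over the points
$\theta'$ with $e^{i\nu\theta'_j}=x_je^{i\nu\theta_j}$ for all $j$. The function
$\theta\mapsto\LL(H_\theta)$ is a trigonometric polynomial with the same mean
as $H$.

Let $q$ be real of degree at most $c_0\ell\nu/2$. Grouping its frequencies
modulo $\nu$ gives $q=\sum_\omega e^{i\omega\cdot\theta}q_\omega(\nu\theta)$,
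with one frequency $\omega$ of $q$ from each class that occurs and with
$\deg q_\omega\leq c_0\ell$. Averaging $q^2=|q|^2$ removes the cross terms, so
$(q^2)_\theta$ is a sum of squares of polynomials in $x$ of degree at most
$c_0\ell$. Consequently, $\LL(\sigma_\theta)$ and $\LL((F\sigma)_\theta)$ are
nonnegative.

The function $F$ is constant on each set over which we average. The identities
$\LL(\mu_iq^2)=\LL(q^2)$ thus give
$\LL((F\sigma)_\theta)=\beta(\theta)\LL(\sigma_\theta)$, where $\beta$ is
continuous and $\beta(0)\leq\frac34-0.95^3<0$. Hence $\LL(\sigma_\theta)$
vanishes near $\theta=0$, and therefore everywhere. So $\sigma$ is nonnegative
with mean zero.
\end{proof}

\begin{example}[Arbitrarily small width]\label{exa:thin}
Let $n$ be large, set $\ell=\lfloor n/2\rfloor$, and let $t$ be the least odd
integer with $t\geq2\sqrt\ell$. The number $r_0=\sin(\pi/(2t))$ satisfies
$T_t(r_0)=\pm1$ and $\ell r_0^2<1$. For $1\leq j\leq\ell$, put
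$z_j=x_{2j-1}+ix_{2j}$ and $w_j=T_t(r_0)T_t(|z_j|)z_j/|z_j|$. Each $w_j$ is an
odd polynomial in $x$ of degree $t$ with $|w_j|\leq1$ on $\SS^n$. For even
$\nu$, the function $\frac34-p(\Re w_1^\nu,\dots,\Re w_\ell^\nu)$ on $\SS^n$
takes values in $[\frac14,\frac54]$ and extends to a form $f$ of degree
$3t\nu$. Lemma~\ref{lem:circle} gives $\wid(f)\geq1/(11t\nu)$.

Suppose that $k\leq c_0\ell\nu/4$, that $g\in\Sigma_{2k}$, and that $fg$ is a
sum of squares. For large $n$, we have $k+3t\nu/2\leq c_0\ell\nu/2$. Rotating
the $z_j$ independently moves a point of $\SS^n$ along a torus. When all
$|z_j|$ are close to $r_0$, Lemma~\ref{lem:torus} with $A=0$ shows that $g$
vanishes on this torus. Hence $g$ vanishes on a nonempty open subset of
$\SS^n$, and $g=0$. Given any $0<\delta\leq1/(22t)$, take the largest even $\nu$
with $11t\nu\leq1/\delta$. We obtain a form of width at least $\delta$ all of
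whose multipliers have degree at least a constant times $\sqrt n/\delta$.
\hfill$\diamond$
\end{example}

\begin{example}[A joint lower bound in dimension and degree]\label{exa:nd}
Let $\ell=n$ be large. For large $A$, the quartic
$Q(y)=\frac34-p(y)+A\sum_j(y_j^2-1)^2$ is positive on $\RR^n$. For any
$\nu\geq1$, the homogenization $f$ of $Q(T_\nu(x_1),\dots,T_\nu(x_n))$ is a
positive definite form of degree $4\nu$. Substituting $x_0=1$ and
$x_j=\cos\theta_j$ turns $f$ into the function $F$ of Lemma~\ref{lem:torus}
with all $a_j=1$. Hence $fg$ is not a sum of squares for any nonzero
$g\in\Sigma_{2k}$ with $k\leq c_0n\nu/4$. Any degree bound valid for all
nonnegative forms of degree $2d\geq4$ on $\PP^n$ must therefore have order at
least $nd$. \hfill$\diamond$
\end{example}

\end{document}
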